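\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\def\Z{{\bf Z}}\def\RR{{\bf R}}\def\CC{{\bf C}}\def\HH{{\bf H}}\def\PP{{\bf P}}
\def\A{{\mathscr A}}\def\C{{\mathscr C}}\def\D{{\mathscr D}}\def\E{{\mathscr E}}\def\F{{\mathscr F}}
\def\N{{\mathscr N}}\def\P{{\mathscr P}}\def\T{{\mathscr T}}\def\LL{{\mathscr L}}\def\OO{{\mathscr O}}
\def\Hom{{\rm Hom}}\def\map{{\rm map}}\def\Perf{{\rm Perf}}\def\Sec{{\rm Sec}}\def\rk{{\rm rk}}
\def\im{{\rm Im}\,}\def\re{{\rm Re}\,}\def\e{\varepsilon}\def\f{\varphi}
\def\K{\underline K}\def\Nil{\underline Nil}\def\fl{\longrightarrow}
\def\noi{\noindent}\def\sk{\vskip 12pt}\def\cqfd{\hfill$\square$}
\begin{document}

\centerline{\bf Negative K-theory and functors Nil of complete rank rings.}
\vskip 36pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noi{\bf Abstract.} We prove that a von Neumann regular ring which is complete for a rank function has no negative K-theory and is K-regular, although its polynomial rings need not be coherent. This applies to the algebra of operators affiliated with any finite von Neumann algebra. It also gives a stable Quillen--Suslin theorem with degree bounds independent of the size of the matrices. The usual noetherian argument is replaced by a deformation of stability conditions whose charges are not discrete.
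\sk
\noi{\bf Keywords:} Negative K-theory, functor Nil, rank ring, stability condition.

\noi{\bf Mathematics Subject Classification (2020):} 19D35, 16E50, 18G80, 14F08.
\vskip 24pt
\noi{\bf Introduction.}
\sk
Let $\K(A)$ be the nonconnective K-theory spectrum of a ring $A$. If $S$ is a left-flat bimodule with tensor algebra $T(S)$, the work of Waldhausen [W] and Vogel [V1] provides a spectrum $\Nil(A,S)$ and a splitting
$$\K(T(S))\simeq \K(A)\times\Omega^{-1}\Nil(A,S).$$
The spectra $\Nil$ are the obstructions to excision for generalized free products.

When $A$ is regular noetherian, both $\Nil(A,S)$ and the negative part of $\K(A)$ vanish. When $A$ is only regular coherent, one still has $K_{-1}(A)=0$ by [Sc], and $Nil_i(A,S)=0$ for $i\geq0$ by d\'evissage. The standard way to reach lower degrees is to pass to Laurent polynomial rings over $A$, and it requires these rings to be coherent. This can fail [So]. Nor is there a purely formal substitute: Neeman [N] found an abelian category with $K_{-2}\neq0$. We show that completeness for a real-valued dimension is a substitute.

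A {\sl rank ring} is a von Neumann regular ring $R$ with a function $\rk:R\to[0,1]$ such that $\rk(1)=1$, $\rk(a)>0$ for $a\neq0$, $\rk(ab)\leq\min(\rk(a),\rk(b))$, and $\rk$ is additive on orthogonal idempotents. It is {\sl complete} if the metric $\rk(a-b)$ is complete. Examples are the matrix rings over division rings, their countable products, and the coordinate rings of von Neumann's irreducible continuous geometries ([G], chapters 19 and 21). Another example is the algebra ${\mathscr U}(M)$ of operators affiliated with a von Neumann algebra $M$ having a faithful normal tracial state [T]. For an arbitrary finite $M$, the algebra ${\mathscr U}(M)$ is a product of such rings. All these rings are regular coherent, but already $R[t]$ need not be coherent (example 4.8).
\sk
\noi{\bf Theorem 1.} {\sl Let $R$ be a product of complete rank rings. Then:

$\bullet$ $K_i(R)=0$ for every $i<0$

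$\bullet$ the map $\K(R)\to\K(R[t_1,\dots,t_n])$ is a homotopy equivalence for every $n$.

\noi In particular this holds for $R={\mathscr U}(M)$, where $M$ is any finite von Neumann algebra.}
\sk
For simple rings we can also treat twisted Nil spectra.
\sk
\noi{\bf Theorem 2.} {\sl Let $R$ be a simple complete rank ring. Let $S$ be a filtered colimit of $R$-bimodules which are finitely generated projective on the left. Then $\Nil(R,S)$ is contractible.}
\sk
The first theorem has a quantitative form.
\sk
\noi{\bf Theorem 3.} {\sl For all integers $n$ and $d$ there is an integer $C$ with the following property. Let $R$ be a complete rank ring and $e\in R[t_1,\dots,t_n]$ be an idempotent of degree at most $d$. Then there is a matrix $g\in GL_{2C+1}(R[t_1,\dots,t_n])$ such that $g$ and $g^{-1}$ have degree at most $C$ and
$$g\,{\rm diag}(e,1_C,0_C)\,g^{-1}={\rm diag}(e(0),1_C,0_C).$$}

Take $R=M_N(k)$ for a field $k$. Then an idempotent $N\times N$ polynomial matrix becomes constant after a stabilization which is linear in $N$ and a change of basis whose degree does not depend on $N$.

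These results come from a statement about stable categories. The stability structures in it are defined in 1.3. They are Bridgeland stability conditions in which the existence of finite Harder--Narasimhan filtrations is replaced by a completeness axiom.
\sk
\noi{\bf Theorem 4.} {\sl Let $\C$ be a small $\Z$-linear stable $\infty$-category admitting a stability structure. Then the map
$$K_0(\C)\fl K_0(\C\otimes\Z[t_1^{\pm1},\dots,t_n^{\pm1}])$$
is bijective for every $n$, and $K_i(\C)=0$ for every $i<0$.}
\sk
For categories with a bounded t-structure, Antieau, Gepner and Heller [AGH] proved that $K_{-1}$ vanishes, and that all negative groups vanish if the heart is noetherian. The first of these results is used below. The hearts that occur here are in general not noetherian.

Theorem 1 of [V1] asserts that $\Nil(A,S)$ is contractible for every regular coherent ring $A$. In negative degrees its proof ([V1], 2.14) uses the coherence of $A[t]$, so it does not apply to our rings. A more general vanishing statement appears in the preprint [V2]. We use neither assertion, and neither concerns the negative K-groups of $A$ itself.

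Several ideas are borrowed from algebraic geometry. Section 1 adapts Bridgeland's deformation theorem [Br], and lemma 2.3 adapts the use of quadratic forms in [BMS]. Stability conditions on products with a curve are due to Liu [Liu]. Li [Li] made the twist by a line bundle move phases very little, in order to restrict stability conditions to subvarieties by a criterion of Polishchuk [P]. We follow the same plan in a different setting. Those works rely on discrete charges and noetherian hearts, so we give an independent construction on products with $\PP^1$.

The method does not reach a von Neumann algebra $M$ itself, because $M$ has nonzero finitely presented modules of dimension zero. We prove nothing about the K-regularity of $M$.
\sk
Section 1 develops stability structures and their deformations. In section 2 we construct on $\C\otimes\Perf((\PP^1)^n)$ t-structures which are almost invariant under twisting. Theorem 4 is deduced in section 3. Section 4 contains the proofs of theorems 1, 2 and 3, and a consequence for Whitehead spectra.
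\vskip 24pt

\noi{\bf 1. Slicings and their deformations.}
\sk
We use the following conventions.

$\bullet$ A {\sl stable category} is a small idempotent complete $\Z$-linear stable $\infty$-category. For a scheme $X$ we write $\C(X)=\C\otimes\Perf(X)$.

$\bullet$ Angles are measured in units of $\pi$. We set $\Sec(a,b]=\{\rho e^{i\pi\f}:\rho>0,\ a<\f\leq b\}$.

$\bullet$ The letter $c$ denotes positive constants which may change from line to line.
\sk
\noi{\bf 1.1 Definition:} {\sl A {\rm size} on a stable category $\C$ is a function $X\mapsto|X|\in[0,\infty)$ which vanishes only on zero objects, is invariant under isomorphisms and shifts, and satisfies $|Y|\leq|X|+|X'|$ for every exact triangle $X\to Y\to X'$.

A {\rm slicing} $\P$ of $\C$ is a family of bounded t-structures $(\C_{>a},\C_{\leq a})$, $a\in\RR$, such that $\C_{>a+1}=\C_{>a}[1]$ and $\C_{\leq a}=\bigcap_{b>a}\C_{\leq b}$.}
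\sk
So $\Hom(\C_{>a},\C_{\leq a})=0$, and every $X$ lies in an exact triangle $X_{>a}\to X\to X_{\leq a}$. We set
$$\C(a,b]=\C_{>a}\cap\C_{\leq b},\qquad X(a,b]=(X_{>a})_{\leq b},\qquad \C_{\geq a}=\bigcap_{b<a}\C_{>b}.$$
An object has {\sl width} $\leq w$ if it lies in some $\C(a,a+w]$.

The category $\C(a,a+1]$ is a heart. For $a<b<a+1$ it has the torsion pair $(\C(b,a+1],\C(a,b])$. The first class is therefore closed under quotients, and the second under subobjects.

For two slicings we write $d(\P,\P')\leq\e$ if $\C_{>a+\e}\subset\C'_{>a}\subset\C_{>a-\e}$ for all $a$. This defines a metric with values in $[0,\infty]$.

From now on $\C$ is equipped with a size. A direct or inverse sequence $(X_i)$ is {\sl summable} if its terms lie in a common $\C(a,b]$ and the sizes of the cones of its transition maps have a finite sum.
\sk
\noi{\bf 1.2 Definition:} {\sl A slicing is {\rm complete} if the following conditions hold.

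(C1) There is a constant $c$ such that $|X_{>a}|\leq c|X|$ for all $X$ and $a$.

(C2) Every summable direct (resp. inverse) sequence has a colimit (resp. limit) $X$ in $\C$, and the sizes of the cones of the maps $X_i\to X$ (resp. $X\to X_i$) tend to $0$.

(C3) The classes $\C_{\geq a}$ and $\C_{\leq a}$ are closed under these colimits and limits.}
\sk
Condition (C2) passes to any slicing at finite distance. Suppose an exact functor between two such categories multiplies sizes by at most a constant and sends each $\C(a,b]$ into a bounded range. Then it preserves the colimits and limits of (C2), since the cone of the comparison map has arbitrarily small size.
\sk
\noi{\bf 1.3 Definition:} {\sl Let $0\leq\eta\leq1/40$. A homomorphism $Z:K_0(\C)\to\CC$ is an {\rm $\eta$-charge} for a slicing if there is a constant $c$ such that:

$\bullet$ $|Z(X)|\leq c|X|$ for every $X$

$\bullet$ for $b-a\leq1/2$ and every nonzero $X\in\C(a,b]$, one has $|X|\leq c|Z(X)|$ and $Z(X)\in\Sec(a-\eta,b+\eta]$.

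\noi A {\rm stability structure} is a complete slicing together with a $0$-charge.}
\sk
It suffices to check the second condition for $b-a\leq w$, for some $w>0$. Indeed, one cuts $X$ into thin slices, whose charges lie in a sector of angle less than $1$.
\sk
\noi{\bf 1.4 Lemma:} {\sl Suppose a slicing satisfies (C1) and has a $0$-charge. For each $\e>0$ there is a constant $c$ with the following property. If $S$ is the cone of a map $X\to Y$ or $Y\to X$, then
$$Y\in\C_{>a}\ \Longrightarrow\ |X_{\leq a-\e}|\leq c|S|,\qquad Y\in\C_{\leq a}\ \Longrightarrow\ |X_{>a+\e}|\leq c|S|.$$
In particular (C2) implies (C3) for such a slicing.}
\sk
\noi{\bf Proof:} Let $Y\in\C_{>a}$ and $\e\leq1/4$. After shifting $S$, there is a triangle $S\to X\to Y$ or $Y\to X\to S$. In both cases $X_{\leq a-1}\simeq S_{\leq a-1}$, and $X(a-1,a]$ is a quotient of $S(a-1,a]$.

The function $h=\im(e^{-i\pi(a-1)}Z)$ is additive and nonnegative on the heart $\C(a-1,a]$. On $\C(a-3/4,a-\e]$ it bounds the size, up to a constant depending on $\e$. Hence
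$$|X(a-3/4,a-\e]|\leq c\,h(S(a-1,a])\leq c|S|.$$
The same argument with $a-1/4$ in place of $a$ bounds $X(a-1,a-3/4]$. Together with the bound on $X_{\leq a-1}$ given by (C1), this proves the first implication.

The second one is proved in the same way, using that $X(a,a+1]$ is a subobject of $S(a,a+1]$.\cqfd
\sk
\noi{\bf 1.5 Lemma:} {\sl Let $\P$ and $\P'$ be slicings with $d(\P,\P')\leq1/10$. Suppose $Z$ is an $\eta$-charge for $\P$ and a $0$-charge for $\P'$. Then $d(\P,\P')\leq\eta$.}
\sk
\noi{\bf Proof:} Set $\delta=1/10$. Truncations are taken for $\P$.

Let $G\in\C'_{\leq a}$ and $A=G_{>a+\eta}$. Then $A\in\C(a+\eta,a+\delta]$. The triangle $G_{\leq a+\eta}[-1]\to A\to G$ shows that $A\in\C'_{\leq a}$, so $A\in\C'(a-\delta,a]$. If $A\neq0$, its charge lies in the two disjoint sectors $\Sec(a,a+\delta+\eta]$ and $\Sec(a-\delta,a]$. So $A=0$.

Similarly, if $G\in\C'_{>a}$, the object $G_{\leq a-\eta}$ lies in $\C(a-\delta,a-\eta]$ and in $\C'(a,a+\delta]$. Hence it is zero.\cqfd
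\sk
The next proposition is the place where completeness is needed.
\sk
\noi{\bf 1.6 Proposition:} {\sl Let $Z$ be an $\eta$-charge for a complete slicing $\P$. There is a unique stability structure $(\P',Z)$ with $d(\P,\P')\leq1/10$, and it satisfies $d(\P,\P')\leq\eta$.}
\sk
\noi{\bf Proof:} Uniqueness follows by applying lemma 1.5 twice. For existence we may suppose $\eta>0$.

For $\f\in\RR$ set $\A_\f=\C(\f-1/2,\f+1/2]$ and write $e^{-i\pi\f}Z=\rho_\f+i\delta_\f$. Let $\T_\f\subset\A_\f$ be the class of objects all of whose nonzero quotients have $\delta_\f>0$. Let $\F_\f$ be the class of objects all of whose subobjects have $\delta_\f\leq0$. These classes are closed under extensions, and $\Hom(\T_\f,\F_\f)=0$. Moreover
$$\C(\f+\eta,\f+1/2]\subset\T_\f\qquad\hbox{and}\qquad\C(\f-1/2,\f-\eta]\subset\F_\f.$$

{\sl Step 1: $(\T_\f,\F_\f)$ is a torsion pair in $\A_\f$.} We drop the index $\f$. It is enough to decompose an object $F\in\C(\f-\eta,\f+\eta]$. We shall find a subobject $A\subset F$ which maximizes $\delta$ and is minimal with this property. Then $A\in\T$ and $F/A\in\F$.

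Set $\N=\C_{\geq\f-\eta}\cap\C_{\leq\f+\eta}$. On $\N$ we have $|X|\leq c\rho(X)$ and $|\delta|\leq\rho$. Let $\LL$ be the set of subobjects $A\subset F$ such that $A$ and $F/A$ lie in $\N$. If $A\subset A'$ are in $\LL$, then $A'/A\in\N$. So $\rho$ is strictly increasing on $\LL$ and bounded by $\rho(F)$.

It follows that every monotone sequence $(A_i)$ in $\LL$ is summable, and so is the sequence $(F/A_i)$. By (C2) and (C3), their colimits or limits form an exact sequence $0\to A\to F\to F/A\to0$ with terms in $\N$. Thus $A\in\LL$, it is the supremum or the infimum of the $A_i$, and $Z(A_i)$ tends to $Z(A)$.

For a subobject $B\subset F$, set $B^-=B_{>\f-\eta}$, and let $B^+$ be the inverse image in $F$ of $(F/B)_{>\f+\eta}$. Neither operation decreases $\delta$, and $\delta(B^+)>\delta(B)$ if $B^+\neq B$. If $B\in\C_{\geq\f-\eta}$, then $B^+$ is the least element of $\LL$ containing $B$. Hence the supremum $s$ of $\delta$ on all subobjects equals its supremum on $\LL$, and it is finite. Moreover, if $B$ is a maximizer, then $B^-$ is a maximizer lying in $\LL$.

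For $A,A'\in\LL$, the subobjects $A\vee A'=(A+A')^+$ and $A\wedge A'=(A\cap A')^-$ lie in $\LL$, and
$$\delta(A\vee A')+\delta(A\wedge A')\geq\delta(A)+\delta(A').$$
Choose $A_j\in\LL$ with $\delta(A_j)\geq s-2^{-j}$. Then $\delta(A_j\vee\dots\vee A_k)\geq s-2^{1-j}$ for all $k\geq j$. The suprema of these sequences in $k$ form a decreasing sequence in $j$, whose infimum is a maximizer.

The maximizers in $\LL$ are closed under $\wedge$ and under infima of decreasing sequences. So one of them has the least possible value of $\rho$. It is minimal among all maximizers, and step 1 is complete.

Let $(\C'_{>\f},\C'_{\leq\f})$ be the tilt of $\A_\f$ at this torsion pair. Thus $\C'_{>\f}$ is generated under extensions by $\C_{>\f+1/2}$ and $\T_\f$. We have
$$\C'_{>\f+1}=\C'_{>\f}[1]\qquad\hbox{and}\qquad\C_{>\f+\eta}\subset\C'_{>\f}\subset\C_{>\f-\eta}.$$
The new truncation of $X$ is an extension of $X_{>\f+\eta}$ and of the subobject $A$ of $F=X(\f-\eta,\f+\eta]$ found above. Since $|A|\leq c\rho(F)\leq c|X|$, condition (C1) holds.

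{\sl Step 2: $\C'_{\leq\psi}\subset\C'_{\leq\f}$ for $\psi<\f$.} This is clear if $\f-\psi\geq2\eta$. Otherwise it suffices to treat an object $G\in\F_\psi\cap\C(\psi-\eta,\psi+\eta]$. Let $A\to G\to Q$ be its decomposition for $(\T_\f,\F_\f)$. Then
$$A\in\C(\f-\eta,\psi+\eta]\qquad\hbox{and}\qquad Q\in\C(\psi-\eta,\f+\eta].$$
So $A$ is also a subobject of $G$ in $\A_\psi$, and $\delta_\psi(A)\leq0$. If $A\neq0$, then $\delta_\f(A)>0$ and $Z(A)\in\Sec(\f-2\eta,\psi+2\eta]$. This forces $\delta_\psi(A)>0$. Hence $A=0$.

{\sl Step 3: $Z$ is a $0$-charge.} Let $X\neq0$ lie in $\C'(a,b]$ with $b-a\leq\eta$. Then $X\in\C(a-\eta,b+\eta]$. So $|X|\leq c|Z(X)|$ and $X\in\T_a\cap\F_b$, which gives $Z(X)\in\Sec(a,b]$.

In particular no nonzero object lies in $\C'(a,b]$ for every $b>a$. Therefore $\C'_{\leq a}=\bigcap_{b>a}\C'_{\leq b}$, and $\P'$ is a slicing. It inherits (C2), and (C3) follows from lemma 1.4.\cqfd
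\sk
\noi{\bf 1.7 The norm of a stability structure.}
\sk
Let $\sigma=(\P,Z)$ be a stability structure, and let $\lambda:K_0(\C)\to\CC$ be a homomorphism with $|\lambda(X)|\leq c|X|$. We set
$$\|\lambda\|_\sigma=\lim_{w\to0}\ \sup\bigl\{|\lambda(X)|/|Z(X)|\ :\ X\neq0\hbox{ of width}\leq w\bigr\}<\infty.$$
Cutting into thin slices shows that, for $X$ of width $\leq w<1$,
$$|\lambda(X)|\leq\|\lambda\|_\sigma\,|Z(X)|/\cos(\pi w/2).\leqno(1)$$
We say that $\sigma'=(\P',Z')$ is {\sl $\e$-close} to $\sigma$ if $d(\P,\P')\leq\e$ and $\|Z'-Z\|_\sigma\leq\e$. We also write $d(\sigma,\sigma')$ for $d(\P,\P')$. Two facts follow from the definitions and (1).

(a) If $\|Z'-Z\|_\sigma\leq\eta\leq1/40$, then $Z'$ is an $\eta$-charge for $\P$.

(b) If $\sigma'$ is $1/40$-close to $\sigma$, then $\|\lambda\|_{\sigma'}\leq2\|\lambda\|_\sigma$ for every $\lambda$.

Let $U$ be an autoequivalence of $\C$ such that $U^{\pm1}$ multiply sizes by at most a constant. We denote by $U^*\sigma$ the stability structure $(U^{-1}\P,Z\circ U)$.
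\vskip 24pt

\noi{\bf 2. The category $\C(\PP^1)$ and the twist functor.}
\sk
\noi{\bf 2.1 The charges $Z_z$.}
\sk
Let $\sigma=(\P,Z)$ be a stability structure on $\C$, and set $\D=\C(\PP^1)$. Denote by $T$ the twist $F\mapsto F(1)$, and set $V_j(F)=R\Gamma(F(-j))\in\C$. By Beilinson's theorem [Be], the functor $F\mapsto(V_1\rightrightarrows V_0)$ identifies $\D$ with the category of Kronecker diagrams in $\C$. We give $\D$ the size $|F|=|V_0|+|V_1|$. The Euler sequence gives an exact triangle
$$V_1\fl V_0\oplus V_0\fl V_{-1}.\leqno(2)$$
Hence $T^{\pm1}$ multiply sizes by at most a constant. For $z\in\CC$ we set
$$\chi=Z(V_0),\qquad r=Z(V_0)-Z(V_1),\qquad Z_z=\chi-zr=(1-z)Z(V_0)+zZ(V_1).$$
By (2) we have $Z_z\circ T=Z_{z-1}$.

Let $\P^0$ be the slicing of $\D$ obtained by applying $\P$ to $V_0$ and $V_1$. Limits and colimits of diagrams are computed termwise, so $\P^0$ is complete. For $0<x<1$, the pair $\sigma_x=(\P^0,Z_x)$ is a stability structure.
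\sk
\noi{\bf 2.2 Lifts.}
\sk
A {\sl lift} over a subset of $\CC$ is a family of stability structures $\tau_z$ on $\D$, continuous for $d$, such that $\tau_z$ has charge $Z_z$. The results 1.5, 1.6 and 1.7 give the following.

$\bullet$ A stability structure $\tau$ with charge $Z_z$ extends to a lift over the disc with center $z$ and radius $1/(40\|r\|_\tau)$.

$\bullet$ Along a lift, $\|r\|_{\tau_z}$ is locally bounded, and $d(\tau_z,\tau_{z'})\leq|z-z'|\,\|r\|_{\tau_z}$ for $z'$ near $z$.

$\bullet$ Two lifts over a connected set which agree at one point agree everywhere.

Let $\tau$ have charge $Z_z$. Consider the points $\chi(F)/r(F)$ of the Riemann sphere, for $F\neq0$ of width $\leq w$. Let $\Lambda(\tau)$ be the intersection, over $w>0$, of the closures of these sets. Then
$$\|r\|_\tau=1/{\rm dist}(z,\Lambda(\tau)).\leqno(3)$$

\noi{\bf 2.3 Lemma:} {\sl Let $(\tau_t)_{0\leq t\leq1}$ be a lift over a segment $t\mapsto z(t)$. Let $\Delta$ be a closed round disc of the Riemann sphere which does not meet this segment. If $\Lambda(\tau_0)\subset\Delta$, then $\Lambda(\tau_t)\subset\Delta$ for all $t$.}
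\sk
\noi{\bf Proof:} Write $Z^t=Z_{z(t)}$. The disc is defined by an inequality $Q(\chi,r)\geq0$, where $Q$ is a hermitian form of signature $(1,1)$. This form is negative on the kernel of $Z^t$. Completing the square gives
$$Q=\alpha_t|Z^t|^2-|W^t|^2,$$
where $\alpha_t>0$ and $W^t$ is a linear combination of $\chi$ and $r$. Both can be chosen continuous in $t$. Set
$$u(t)=\max(0,\|W^t\|_{\tau_t}^2-\alpha_t).$$
This is a bounded function. It is the maximum of $0$ and of the values of $-Q/|Z^t|^2$ on $\Lambda(\tau_t)$. So $u(t)=0$ if and only if $\Lambda(\tau_t)\subset\Delta$.

Let $h=|s-t|$ be small. By 2.2 and compactness, $d(\tau_s,\tau_t)\leq ch$. An object $F$ of sufficiently small width for $\tau_s$ therefore has width $\leq ch$ for $\tau_t$. Apply (1) to $W^t$. Since the cosine is $1-O(h^2)$, we get
$$-Q(F)\leq(u(t)+ch^2)\,|Z^t(F)|^2\leq(1+ch)(u(t)+ch^2)\,|Z^s(F)|^2.$$
Hence $u(s)\leq(1+ch)(u(t)+ch^2)$. Cut $[0,t]$ into $k$ equal parts. Since $u(0)=0$, we obtain $u(t)\leq c/k$ for all large $k$. So $u(t)=0$.\cqfd
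\sk
Denote by $\HH$ the open upper half-plane.
\sk
\noi{\bf 2.4 Proposition:} {\sl The family $(\sigma_x)_{0<x<1}$ extends uniquely to a lift $(\sigma_z)$ over $\HH\cup(0,1)$. For $z\in\HH$ one has $\|r\|_{\sigma_z}\leq1/\im z$.}
\sk
\noi{\bf Proof:} Set $m(z)=z/(1-z)$. For $0<\beta<\pi/2$, let $\Delta_\beta$ be the complement of the open disc on which $m(z)$ has an argument between $-\beta$ and $\pi-\beta$ radians. Every compact subset of $\HH\cup(0,1)$ is disjoint from $\Delta_\beta$ for small $\beta$.

We have $m(\chi/r)=-Z(V_0)/Z(V_1)$. Hence $m$ sends $\Lambda(\sigma_x)$ into the closed negative half-line of the sphere, and $\Lambda(\sigma_x)\subset\Delta_\beta$ for all $\beta$.

Let ${\mathscr S}$ be the set of stability structures $\tau$ with charge $Z_z$, for some $z\in\HH$, such that $\Lambda(\tau)\cap\HH=\emptyset$. By (3), such a structure has $\|r\|_\tau\leq1/\im z$. So it extends to a lift over the disc of radius $\im z/40$. This lift stays in ${\mathscr S}$, by lemma 2.3 applied to the complement of $\HH$. Hence ${\mathscr S}\to\HH$ is a covering. It is trivial because $\HH$ is simply connected.

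Extend each $\sigma_x$ to a lift over a small disc centered at $x$. These lifts agree on overlaps. Lemma 2.3, applied to the discs $\Delta_\beta$, shows that their parts over $\HH$ lie in ${\mathscr S}$. They form a connected set, so they lie in a single sheet. This sheet is the required extension.\cqfd
\sk
\noi{\bf 2.5 Proposition:} {\sl For every $z\in\HH$ one has $T^*\sigma_{z+1}=\sigma_z$. Consequently $T^*\sigma_z$ is $(1/\im z)$-close to $\sigma_z$.}
\sk
\noi{\bf Proof:} The family $\sigma'_z=T^*\sigma_{z+1}$ is a lift over $\HH\cup(-1,0)$. We shall construct a lift over a small half-circle $z=\e e^{i\pi\theta}$, $0\leq\theta\leq1$, joining $\sigma_\e$ to $\sigma'_{-\e}$. The first assertion then follows from 2.2.

The functor $V_0$ has fully faithful adjoints on both sides, namely $V\mapsto V\otimes\OO$ and $V\mapsto V\otimes\OO(-2)[1]$. Its kernel is the image of the fully faithful functor $V\mapsto V\otimes\OO(-1)$, whose left and right adjoints are $V_1[1]$ and $V_{-1}$. Gluing t-structures along this recollement ([BBD], 1.4.10) gives slicings $\P^\theta$ of $\D$:
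$$\D^\theta_{>a}=\{V_0\in\C_{>a},\ V_1\in\C_{>a-\theta}\},\qquad \D^\theta_{\leq a}=\{V_0\in\C_{\leq a},\ V_{-1}\in\C_{\leq a+1-\theta}\}.$$
For $\theta=0$ this is the slicing of $\sigma_\e$, and for $\theta=1$ it is the slicing of $\sigma'_{-\e}$. We have $d(\P^\theta,\P^{\theta'})\leq|\theta-\theta'|$.

A glued truncation is built from two truncations in $\C$, two cones and the functors above. So (C1) holds. Condition (C2) is inherited from $\P^0$, and (C3) follows from the displayed formulas. Thus $\P^\theta$ is complete.

Set $w=1/200$. We claim that for small $\e$ and all $\theta$, the map $Z_z$ with $z=\e e^{i\pi\theta}$ is a $3w$-charge for $\P^\theta$. Let $F\neq0$ lie in $\D^\theta(a,a+w]$. Then
$$V_0\in\C(a,a+w],\qquad V_1\in\C_{>a-\theta},\qquad V_{-1}[-1]\in\C_{\leq a+w-\theta}.$$
By (2) and lemma 1.4, the object $(V_1)_{>a+2w-\theta}$ has size at most $c|V_0|$. Set $V=V_1(a-\theta,a+2w-\theta]$. Then $|F|\leq|V|+c|V_0|$ and
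$$|Z_z(F)-Z(V_0)-zZ(V)|\leq c\e|V_0|,$$
with $c$ independent of $\e$ and $\theta$. Each of $Z(V_0)$ and $zZ(V)$ is zero or lies in $\Sec(a,a+2w]$. Their sum therefore has modulus at least $c^{-1}(|V_0|+\e|V|)$. For small $\e$ it follows that $Z_z(F)\in\Sec(a-w,a+3w]$, and that $|F|$ is bounded by a constant times $|Z_z(F)|$. This proves the claim.

Proposition 1.6 now gives stability structures $\tau^\theta$ with charge $Z_z$, at distance at most $3w$ from $\P^\theta$. For $\theta'$ near $\theta$ we have $d(\tau^\theta,\tau^{\theta'})\leq1/10$. So lemma 1.5 and 1.7(a) show that this family is continuous. By uniqueness its ends are $\sigma_\e$ and $\sigma'_{-\e}$.

Finally $T^*\sigma_z=\sigma_{z-1}$, and $\|Z_{z-1}-Z_z\|_{\sigma_z}=\|r\|_{\sigma_z}\leq1/\im z$. Summing the inequality of 2.2 along the horizontal segment gives $d(\sigma_z,\sigma_{z-1})\leq1/\im z$.\cqfd
\sk
To iterate the construction we need its dependence on $\sigma$ to be uniform.
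\sk
\noi{\bf 2.6 Lemma:} {\sl Let $z=1/2+iy$ with $y>0$. There is a constant $c(y)\geq1$, depending only on $y$, with the following property. If $\sigma'$ is $\e$-close to $\sigma$ and $c(y)\e\leq1/40$, then $\sigma'_z$ is $c(y)\e$-close to $\sigma_z$.}
\sk
\noi{\bf Proof:} Here $\sigma'_z$ denotes the lift constructed from $\sigma'=(\P',Z')$, and $Z'_z$ denotes its charge.

Choose $\beta$ such that $\Delta_\beta$ does not meet the segment from $1/2$ to $z$. By lemma 2.3 and (3), the norm of $r$ along this segment is bounded in terms of $y$ alone, for both lifts. So we can choose points $1/2=z_0,\dots,z_k=z$ on it, with $k$ depending only on $y$, such that consecutive structures of each lift are $1/100$-close.

Set $\lambda_j=(Z'-Z)\circ V_j$ for $j=0,1$. The norm of $\lambda_j$ for $\sigma_{1/2}$ is at most $2\e$. By 1.7(b), its norm for each $\sigma_{z_l}$ is at most $2^{k+1}\e$. With $c(y)=2^{k+2}|z|$ we get
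$$\|Z'_{z_l}-Z_{z_l}\|_{\sigma_{z_l}}\leq c(y)\e.$$
We have $d(\sigma_{z_0},\sigma'_{z_0})\leq\e$. If the distance at $z_l$ is at most $c(y)\e$, the distance at $z_{l+1}$ is at most $1/40+2/100$. By lemma 1.5 it is then at most $c(y)\e$. The lemma follows by induction on $l$.\cqfd
\sk
Let $T_1,\dots,T_n$ be the twists of $\C((\PP^1)^n)$. Iterating 2.1 gives this category the size $\sum_j|R\Gamma(F(-j))|$, where $j$ runs over $\{0,1\}^n$.
\sk
\noi{\bf 2.7 Proposition:} {\sl Suppose $\C$ has a stability structure. For every $n$ and every $\e>0$, there is a stability structure $\sigma$ on $\C((\PP^1)^n)$ such that each $T_i^*\sigma$ is $\e$-close to $\sigma$.}
\sk
\noi{\bf Proof:} We may suppose $\e\leq1/40$, and we argue by induction on $n$. The case $n=0$ is the hypothesis.

Set $y=1/\e$ and $z=1/2+iy$. Choose a stability structure $\tau$ on $\C((\PP^1)^{n-1})$ such that $T_i^*\tau$ is $(\e/c(y))$-close to $\tau$ for $i<n$. Take $\sigma=\tau_z$. Proposition 2.5 gives the condition for $T_n$. For $i<n$, uniqueness of lifts gives $T_i^*(\tau_z)=(T_i^*\tau)_z$, and lemma 2.6 applies.\cqfd
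\vskip 24pt

\noi{\bf 3. Algebraic K-theory of the categories $\C(X)$.}
\sk
We use that nonconnective K-theory of stable categories commutes with filtered colimits and sends exact sequences to fibrations [BGT]. We also use the following result: {\sl if a stable category has a bounded t-structure, its group $K_{-1}$ is zero} ([AGH], theorem 1.1).
\sk
\noi{\bf 3.1 The categories $\E_m$.}
\sk
Let $\D$ be a stable category. Suppose given exact endofunctors $I_m$, where $m$ runs over the powers of $2$, and compatible natural maps $I_{2m}\to I_m\to{\rm id}$. Assume that $I_{2m}F\to I_mF$ is null whenever $I_mF\to F$ is null. Let $\T\subset\D$ be the full subcategory of objects $F$ such that $I_mF\to F$ is null for some $m$.

Let $\Gamma_m$ be the cone of $I_m\to{\rm id}$, and let $u:{\rm id}\to\Gamma_m$ be the canonical map. We denote by $\E_m$ the stable category of objects $F\in\D$ equipped with a map $\nu:\Gamma_mF\to F$ and a homotopy $\nu u\simeq{\rm id}$. Its mapping spectra lie in fibrations
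$$\map_{\E_m}(F,G)\fl\map_\D(F,G)\fl\map_\D(I_mF[1],G).\leqno(4)$$
The maps $\Gamma_{2m}\to\Gamma_m$ induce functors $\E_m\to\E_{2m}$.
\sk
\noi{\bf 3.2 Lemma:} {\sl The forgetful functors induce an equivalence from the colimit of the $\E_m$ to $\T$.

Let $(\D_{>0},\D_{\leq0})$ be a bounded t-structure such that $I_m[1]$ preserves $\D_{>0}$. Then $\E_m$ has a bounded t-structure for which the forgetful functor is t-exact.}
\sk
\noi{\bf Proof:} An object $F$ lifts to $\E_m$ if and only if $I_mF\to F$ is null. In that case the transition maps on the last term of (4) are null from stage $m$ on. So the functor from the colimit is fully faithful, with image $\T$.

For the second assertion, define both classes in $\E_m$ by their underlying objects. They are orthogonal by (4).

Let $(F,\nu)\in\E_m$ and $F'=F_{>0}$. The object $\Gamma_mF'$ is an extension of $F'$ and $I_mF'[1]$, so it lies in $\D_{>0}$. For every $W\in\D_{>0}$, the spaces of maps from $W$ to $F'$ and to $F$ are equivalent. Hence $\nu$ and its homotopy lift to $F'$, and $F'\to F$ becomes a map in $\E_m$. Its cone has underlying object $F_{\leq0}$.\cqfd
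\sk
Let $X=(\PP^1)^n$, let $U={\rm Spec}\,\Z[t_1^{\pm1},\dots,t_n^{\pm1}]\subset X$, and let $D$ be the complementary divisor. Thus $\OO(D)\simeq\OO(2,\dots,2)$.
\sk
\noi{\bf 3.3 Proposition:} {\sl Let $\C$ be a stable category. Suppose that for every $m$ the category $\C(X)$ has a bounded t-structure such that tensoring with $\OO(-mD)[1]$ preserves $\C(X)_{>0}$. Then $K_0(\C)\to K_0(\C(U))$ is bijective.}
\sk
\noi{\bf Proof:} Apply 3.1 to $\D=\C(X)$ and $I_m=\OO(-mD)\otimes-$. The hypothesis of 3.1 holds because $I_{2m}F\to I_mF$ is a twist of $I_mF\to F$.

Maps from $F$ to $G$ in $\C(U)$ are the colimit of the maps from $I_mF$ to $G$ in $\C(X)$. So $\T$ is the kernel of the localization $\C(X)\to\C(U)$, and there is an exact sequence
$$K_0(\C(X))\fl K_0(\C(U))\fl K_{-1}(\T).$$
By lemma 3.2 each $\E_m$ has a bounded t-structure. These t-structures need not be compatible with one another. But they give $K_{-1}(\E_m)=0$ for every $m$, and hence $K_{-1}(\T)=0$.

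The group $K_0(\C(X))$ is generated by the objects $V\otimes L$, with $V\in\C$ and $L$ a line bundle. These line bundles are trivial on $U$. So the map of the proposition is surjective. Evaluation at $t_1=\dots=t_n=1$ is a retraction of it.\cqfd
\sk
\noi{\bf 3.4 Proof of theorem 4.}
\sk
Fix $m$ and apply proposition 2.7 with $\e=1/(2mn)$. Tensoring with $\OO(mD)$ is a product of $2mn$ twists $T_i$, so it moves the slicing by a distance at most $1$. Hence tensoring with $\OO(-mD)$ sends $\C(X)_{>0}$ into $\C(X)_{>-1}$. Proposition 3.3 gives the first assertion.

By the fundamental theorem of K-theory, multiplication by the product of the classes of $t_1,\dots,t_n$ embeds $K_{-n}(\C)$ in the kernel of the evaluation $K_0(\C(U))\to K_0(\C)$. This kernel is zero.\cqfd
\vskip 24pt

\noi{\bf 4. Complete rank rings.}
\sk
\noi{\bf 4.1 The category $\N$.}
\sk
Let $R$ be a complete rank ring. The rank extends to the ring $M_\infty(R)$ of finite matrices. It is subadditive there, and additive on block sums ([G], chapter 16). Let $\widehat M$ be the completion of $M_\infty(R)$ for the rank metric.

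The ring $\widehat M$ is von Neumann regular. Indeed, suppose $xyx=x$ in $M_\infty(R)$, and let $x'$ be another matrix. The matrix $q=x'-x'yx'$ has rank at most $3\,\rk(x'-x)$. Choose $v$ with $qvq=q$ and $\rk(v)\leq\rk(q)$, and set $y'=y+(1-yx')v(1-x'y)$. Then $x'y'x'=x'$ and $\rk(y'-y)\leq\rk(q)$. So quasi-inverses can be chosen convergent along a rapidly convergent sequence.

Let $\N$ be the category whose objects are the idempotents of $\widehat M$, with $\Hom(e,f)=f\widehat Me$. Block sums make it additive. By regularity it is an abelian category in which every exact sequence splits. The function $\dim e=\rk(e)$ is additive, and positive on nonzero objects.

Since $M_k(R)$ is complete, $\N$ contains the finitely generated projective $R$-modules as a full subcategory. Every nonzero object receives a nonzero map from $R$.

Suppose $\sum\dim P_i<\infty$. The $P_i$ can be placed in disjoint blocks, and their sum converges to an object $\bigoplus P_i$. By completeness this object is both a coproduct and a product in $\N$.

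Let $\C$ be the stable category of bounded complexes in $\N$. Every object is the sum of its shifted homology objects. We define $|X|$ to be the total dimension of the homology, and $Z(X)$ to be the Euler characteristic. Let $\C_{>a}$ consist of the complexes with homology in degrees $>a$.
\sk
\noi{\bf 4.2 Lemma:} {\sl These data form a stability structure on $\C$.}
\sk
\noi{\bf Proof:} Only (C2) needs an argument. By duality we consider direct sequences, and we may work one degree at a time. Let $P_0\to P_1\to\cdots$ be a sequence in $\N$ whose kernels and cokernels have summable dimensions.

Let $C_0=P_0$, and let $C_i$ be a complement in $P_i$ of the image of $P_{i-1}$. Set $S_i=C_0\oplus\dots\oplus C_i$, and let $N_i$ be the kernel of the surjection $S_i\to P_i$. The $N_i$ increase, and $N_{i+1}/N_i$ is the kernel of $P_i\to P_{i+1}$.

Let $S=\bigoplus C_i$, and let $N$ be the sum of complements of $N_{i-1}$ in $N_i$, with $N_{-1}=0$. The map $N\to S$ has rank at least $\dim N_i$ for every $i$, so it is injective. Let $P$ be its cokernel. The cone of $P_i\to P$ has size at most $\dim(S/S_i)+\dim(N/N_i)$, which tends to $0$.

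For $Y\in\N$ we have exact sequences
$$0\fl\Hom(P_i,Y)\fl\Hom(S_i,Y)\fl\Hom(N_i,Y)\fl0.$$
The last two towers are surjective. Their limits are $\Hom(S,Y)$ and $\Hom(N,Y)$, and the map between these limits is onto. So the first tower has limit $\Hom(P,Y)$ and has no $\lim^1$. Hence $P$ is the colimit in $\C$.\cqfd
\sk
A {\sl central idempotent} of $\N$ is an idempotent endomorphism $z$ of the identity functor. It splits $\N$ as a product, and each object as $P=Pz\oplus P(1-z)$. The next lemma is the usual comparability argument (compare [G], chapter 9).
\sk
\noi{\bf 4.3 Lemma:} {\sl For $P,Q\in\N$ there is a central idempotent $z$ such that $Pz$ embeds in $Qz$ and $Q(1-z)$ embeds in $P(1-z)$.

If $\dim(Pz)\leq c\dim(Rz)$ for every central idempotent $z$, then $P$ is a finitely generated projective $R$-module.}
\sk
\noi{\bf Proof:} Remove successively from $P$ and $Q$ isomorphic summands whose dimension is at least half of the supremum of the possible dimensions. Taking their sums gives $P=P_1\oplus P'$ and $Q=Q_1\oplus Q'$, with $P_1\simeq Q_1$ and $\Hom(P',Q')=0$.

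In the same way, every object $Y$ splits as $Y_0\oplus Y_1$, where $Y_0$ is a sum of summands of $P'$ and $\Hom(P',Y_1)=0$. There are no nonzero maps between objects of these two kinds. So the projections onto the $Y_1$ form a central idempotent $z$. It satisfies $P'z=0$ and $Q'(1-z)=0$, which proves the first assertion.

For the second one, take $Q=R^k$ with $k>c$. Then
$$k\dim(R(1-z))\leq\dim(P(1-z))\leq c\dim(R(1-z)).$$
So $P(1-z)=0$, and $P$ is a summand of $R^k$.\cqfd
\sk
\noi{\bf 4.4 Proposition:} {\sl For every complete rank ring $R$ and every $n$, the map $K_0(R)\to K_0(R[t_1^{\pm1},\dots,t_n^{\pm1}])$ is bijective.}
\sk
\noi{\bf Proof:} Fix $m$, and take on $\C(X)$ the t-structure used in 3.4. The category $\Perf(R)(X)$ is the full subcategory of $\C(X)$ formed by the objects $F$ such that each $R\Gamma(F(-j))$, $j\in\{0,1\}^n$, has finitely generated projective homology.

A central idempotent $z$ splits $\C(X)$ as a product, and truncation respects this splitting. For $F\in\Perf(R)(X)$, condition (C1) therefore gives
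$$|(F_{>0})z|=|(Fz)_{>0}|\leq c|Fz|\leq c\dim(Rz),$$
with constants independent of $z$. By lemma 4.3, $F_{>0}$ lies in $\Perf(R)(X)$. So the t-structure restricts to this subcategory, and proposition 3.3 applies to $\Perf(R)$.\cqfd
\sk
\noi{\bf 4.5 Proofs of theorems 3 and 1.}
\sk
By the fundamental theorem [B], the group $K_0(R[t_1,\dots,t_n])$ injects in $K_0(R[t_1^{\pm1},\dots,t_n^{\pm1}])$. So proposition 4.4 also holds for polynomial rings.

Suppose theorem 3 fails for some $n$ and $d$. For each $j\geq1$ choose a pair $(R_j,e_j)$ for which the conclusion fails with $C=j$. The ring $R=\prod R_j$ is a complete rank ring for the rank $\sum2^{-j}\rk_j$. Since the degrees are bounded, the $e_j$ define an idempotent $e\in R[t_1,\dots,t_n]$.

This idempotent has the same class as $e(0)$. So the conclusion holds for $(R,e)$ with some $C$, and then with every larger one. Projecting to $R_j$ for large $j$ gives a contradiction. This proves theorem 3. The same argument proves its analogue for Laurent polynomials, with $e(1,\dots,1)$ in place of $e(0)$.

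Now let $R$ be any product of complete rank rings $R_j$. Each $M_k(R_j)$ is a complete rank ring. Applying the Laurent form of theorem 3 in every factor shows that proposition 4.4 holds for $R$. By the fundamental theorem, $K_i(R)=0$ for $i<0$ and $NK_i(R)=0$ for $i\leq0$. Since $R$ is regular coherent, we also have $NK_i(R)=0$ for $i>0$ ([W], theorem 4).

We finish with the following consequence of the Farrell--Jones conjecture for $\Z^n$ (see [D]). For every ring $A$, the group $K_q(A[\Z^n])$ is the direct sum of its homological part $\bigoplus_iK_{q-i}(A)^{\binom ni}$ and of copies of the groups $NK_{q-i}(A)$, $0\leq i<n$. For $A=R$ only the homological part is left.

In Bass's decomposition of $K_q(R[\Z^n])$, the iterated groups $N^kK_q(R)$, $1\leq k\leq n$, are summands of the complement of the homological part. So they vanish, and $K_q(R[t_1,\dots,t_n])=K_q(R)$ for all $q$.\cqfd
\sk
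\noi{\bf 4.6 Proof of theorem 2.}
\sk
K-theory commutes with filtered colimits, so we may suppose that $S$ is finitely generated projective on the left. Its left dual $M$ is a bimodule which is finitely generated projective on the right. Maps $x:P\to P\otimes_RS$ correspond to maps $P\otimes_RM\to P$, that is, to module structures over the graded algebra $B=T(M)$. The map $x$ is nilpotent if and only if some ideal $B_{\geq m}$ kills $P$.

Such a module has a finite filtration by the submodules $PB_{\geq j}$, which are finitely generated projective over $R$. Quillen's d\'evissage theorem [Q] therefore gives $Nil_i(R,S)=0$ for $i\geq0$.

Set $R'=R[\Z^n]$, $S'=S[\Z^n]$ and $B'=B[\Z^n]$. By the fundamental theorem, $Nil_{-n}(R,S)$ is a summand of the cokernel of $K_1(R')\to K_1(T(S'))$. By Higman's linearization, this cokernel is generated by the classes of the matrices $1-x$, where $x$ is a nilpotent matrix with entries in $S'$. We have to show that these classes vanish.

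Since $R$ is simple, the only central idempotents of $\N$ are $0$ and $1$. By lemma 4.3, we have $\C=\Perf(R)$, and any two objects of $\N$ are comparable. In particular $P^k$ embeds in $R$ when $\dim P\leq1/k$, and $P$ embeds in $R^k$ when $\dim P\leq k$. It follows that $\dim(P\otimes_RM)\leq2\dim M\dim P$ for all $P$.

Let $\D$ be the category of complexes of $B$-modules which are perfect over $R$. The triangle
$$P\otimes_RM\otimes_RB\fl P\otimes_RB\fl P$$
shows that $\D\subset\Perf(B)$. Apply 3.1 to the functors $I_m=-\otimes_BB_{\geq m}$. Its hypothesis holds because $I_{2m}=I_mI_m$. On underlying complexes, $I_m$ is the functor $-\otimes_RM^{\otimes m}$. So it is t-exact and multiplies sizes by at most a constant.

Give $\D$ and $\E_m$ the size, the slicing and the charge of the underlying complex of $R$-modules. For $\E_m$ this is possible by lemma 3.2. The functors $-\otimes_RM$ and $\Gamma_m$ preserve the limits and colimits of (C2), by the remark following 1.2. So these limits and colimits lift to $\D$ and to $\E_m$. Thus each $\E_m$ has a stability structure. Theorem 4 and lemma 3.2 give
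$$K_0(\T)\simeq K_0(\T(U)).$$
By the filtration above, $K_0(\T)$ is generated by modules on which $M$ acts as zero.

An object $P\in\T$ is a retract of some $\Gamma_mP$. The object $\Gamma_mP$ has a finite filtration by perfect complexes of $R$-modules on which $M$ acts as zero. Hence $\T$ is the thick subcategory of $\Perf(B)$ generated by $R$, and $\T(U)$ is the thick subcategory of $\Perf(B')$ generated by $R'$. The same retract argument shows that $\T(U)$ contains the $B'$-module defined by any nilpotent matrix $x$ over $S'$.

Finally, send an object $(P,x)\in\T(U)$ to the complex $P\otimes_{R'}T(S')$ with its endomorphism $1-x$. This endomorphism is the identity on the generator, so it is always an equivalence. We obtain a homomorphism $K_0(\T(U))\to K_1(T(S'))$. It vanishes on the image of $K_0(\T)$, hence everywhere. So the class of $1-x$ is zero.\cqfd
\sk
The Whitehead spectrum $\underline Wh^R(G)$ is the cofiber of the assembly map for $\K(R[G])$. In [V1] its vanishing is studied for regular noetherian rings $R$.
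\sk
\noi{\bf 4.7 Corollary:} {\sl Let $R$ be a product of complete rank rings. Let $G$ be a torsion free group satisfying the K-theoretic Farrell--Jones conjecture with coefficients in $R$, for instance a torsion free hyperbolic group} [BLR]{\sl. Then $\underline Wh^R(G)$ is contractible.}
\sk
\noi{\bf Proof:} The nontrivial virtually cyclic subgroups of $G$ are infinite cyclic. By the transitivity principle for assembly maps, it is enough to treat $G=\Z$. In that case the homotopy groups of $\underline Wh^R(G)$ are the groups $NK_i(R)\oplus NK_i(R)$, which vanish by theorem 1.\cqfd
\sk
\noi{\bf 4.8 Example:} Let $k$ be a field and $R=\prod_{N\geq1}M_N(k)$. Consider the element $x\in R[t]$ of degree $1$ whose $N$-th component is the map
$$(v_1,\dots,v_N)\mapsto(v_2-tv_1,\dots,v_N-tv_{N-1},0).$$
The kernel of this component is generated by $(1,t,\dots,t^{N-1})$. So the right annihilator of $x$ has a nonzero component for every $N$. But each of its elements has bounded degree, and hence only finitely many nonzero components. This annihilator is therefore not finitely generated. Thus $R[t]$ is not coherent, while theorem 1 applies to $R$.
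\vskip 36pt

\noi{\bf References:}

\begin{list}{}{\leftmargin 48pt \labelsep 8pt \labelwidth 40pt \itemsep 0pt}
\item[{[AGH]}] B. Antieau, D. Gepner and J. Heller -- {\sl K-theoretic obstructions to bounded t-structures}, Invent. Math. {\bf 216} (2019), 241--300.
\item[{[B]}] H. Bass -- {\sl Algebraic K-theory}, Benjamin (1968).
\item[{[BBD]}] A. Beilinson, J. Bernstein and P. Deligne -- {\sl Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).
\item[{[Be]}] A. Beilinson -- {\sl Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. {\bf 12} (1978), 214--216.
\item[{[BGT]}] A. Blumberg, D. Gepner and G. Tabuada -- {\sl A universal characterization of higher algebraic K-theory}, Geom. Topol. {\bf 17} (2013), 733--838.
\item[{[BLR]}] A. Bartels, W. L\"uck and H. Reich -- {\sl The K-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. {\bf 172} (2008), 29--70.
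\item[{[BMS]}] A. Bayer, E. Macr\`\i\ and P. Stellari -- {\sl The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. {\bf 206} (2016), 869--933.
\item[{[Br]}] T. Bridgeland -- {\sl Stability conditions on triangulated categories}, Annals of Math. {\bf 166} (2007), 317--345.
\item[{[D]}] J. F. Davis -- {\sl Some remarks on Nil groups in algebraic K-theory}, arXiv:0803.1641.
\item[{[G]}] K. R. Goodearl -- {\sl Von Neumann regular rings}, second edition, Krieger (1991).
\item[{[Li]}] C. Li -- {\sl Existence of stability conditions on every projective manifold}, preprint (2026).
\item[{[Liu]}] Y. Liu -- {\sl Stability conditions on product varieties}, J. Reine Angew. Math. {\bf 770} (2021), 135--157.
\item[{[N]}] A. Neeman -- {\sl A counterexample to vanishing conjectures for negative K-theory}, Invent. Math. {\bf 225} (2021), 427--452.
\item[{[P]}] A. Polishchuk -- {\sl Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. {\bf 7} (2007), 109--134.
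\item[{[Q]}] D. Quillen -- {\sl Higher algebraic K-theory I}, Lecture Notes in Math. {\bf 341} (1973), 85--147.
\item[{[Sc]}] M. Schlichting -- {\sl Negative K-theory of derived categories}, Math. Z. {\bf 253} (2006), 97--134.
\item[{[So]}] J.-P. Soublin -- {\sl Anneaux et modules coh\'erents}, J. Algebra {\bf 15} (1970), 455--472.
\item[{[T]}] A. Thom -- {\sl $L^2$-invariants and rank metric}, in: $C^*$-algebras and elliptic theory II, Birkh\"auser (2008), 267--280.
\item[{[V1]}] P. Vogel -- {\sl Algebraic K-theory of generalized free products and functors Nil}, arXiv preprint (2019).
\item[{[V2]}] P. Vogel -- {\sl Regular exact categories and algebraic K-theory}, arXiv:2504.08488.
\item[{[W]}] F. Waldhausen -- {\sl Algebraic K-theory of generalized free products}, Annals of Math. {\bf 108} (1978), 135--256.
\end{list}
\end{document}
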